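\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ll}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Optimal regularity for Vlasov--Poisson]{Optimal regularity for the Vlasov--Poisson system in bounded convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov--Poisson system in a bounded convex domain, with specular reflection and a prescribed outward field, and with no flatness assumption at the singular set. In a smooth domain, smooth compatible data give a global solution that is $C^\infty$ up to the boundary. Data in $C^{m,1}$ that are compatible to order $m\geq1$ give a solution of H\"older order $(m+2)/3$, and this order is optimal.
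\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the regularity, up to the boundary, of solutions of the Vlasov--Poisson system in a bounded convex domain $\Omega\subset\R^3$:
\begin{align}
&\pa_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f|_{t=0}=f_0, && x\in\Omega,\ v\in\R^3,\label{V}\\
&E=\nabla\phi,\qquad \Delta\phi=\rho=\textstyle\int f\,dv, && x\in\Omega,\label{P}\\
&E\cdot n=h(x),\qquad f(t,x,v)=f(t,x,v^*), && x\in\pa\Omega.\label{B}
\end{align}
Here $n$ is the outer normal and $v^*=v-2(v\cdot n)n$. We always assume that $f_0$ has compact support in $\bar\Omega\times\R^3$ and that
\begin{equation}\label{data}
f_0\geq0,\qquad h>0,\qquad \iint f_0\,dx\,dv=\int_{\pa\Omega}h\,dS .
\end{equation}

In the whole space, global classical solutions are due to Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sc}, and Lions and Perthame \cite{LP}. A wall can create singularities, as Guo showed \cite{G95}. They originate at the singular set
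\[
\Gamma=\{(x,v):x\in\pa\Omega,\ v\cdot n=0\},
\]
near which the number of reflections per unit time is unbounded.

After work of Guo on the half space \cite{G94} and of Hwang on convex domains \cite{H}, Hwang and Vel\'azquez \cite{HV} proved that \eqref{V}--\eqref{B} has a unique global solution of class $C^{1,\lambda}$. They assume $\pa\Omega\in C^5$, $h\in C^{2,\mu}$ and $f_0\in C^{1,\mu}$, and that $f_0$ is \emph{flat}, that is, constant near $\Gamma$. Since the support is compact, this constant is zero. They also indicate how to treat data that vanish fast enough at $\Gamma$. The Dirichlet condition for $\phi$ was treated in \cite{HJV}. Cesbron and Iacobelli \cite{CI} covered both conditions in uniformly convex $C^{2,1}$ domains. Recently Wu added point charges \cite{W1} and proved the propagation of moments \cite{W2}. The classical solutions in these works have flat data. For general data there is a theory of weak solutions, see \cite{FR}. For related equations, weighted derivative bounds that degenerate at $\Gamma$ appear in \cite{GKTT}, and compatibility conditions of order two for free transport in a disk appear in \cite{KL}.

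Flatness excludes even the simplest equilibria (see Section 8.2). We remove it and determine how regular the solution is at $\Gamma$. If $\Omega$, $h$ and $f_0$ are smooth, the solution is $C^\infty$ up to the whole boundary exactly when $f_0$ satisfies the compatibility conditions of all orders. If $f_0\in C^{m,1}$ satisfies them up to order $m\geq1$, the solution has H\"older order $(m+2)/3$, and in general no more. In particular, the two compatibility conditions of \cite{HV} give a Lipschitz solution that need not be $C^1$, even for smooth data. One further condition gives a classical solution.

The exponent has a simple explanation. A particle that hits the wall with small normal speed $r$ stays within distance $r^2$ of it and bounces about $1/r$ times per unit time. Moving it by $r^3$ in the normal direction therefore shifts its history by a whole bounce. We show that the part of $f$ that oscillates with the bounces has size $r^{m+2}=(r^3)^{(m+2)/3}$.

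This loss of derivatives prevents a direct bootstrap between $f$ and $E$. We first close the nonlinear problem in conormal spaces, where nothing is lost, and then recover normal derivatives by averaging over the bounces. The velocity lemma goes back to Guo \cite{G94,G95}. Our coordinates near $\Gamma$ and our bound on the velocities are variants of those in \cite{HV}. It is classical that a billiard map near grazing is a flow to high order \cite{MM}. To use this idea with coefficients of limited smoothness, we employ the interpolating vector fields of Gelfreich and Vieiro \cite{GV}.

Section 2 fixes the notation and states the results. Section 3 constructs local solutions, and Section 4 studies transport by a given field. Conormal regularity is proved in Section 5, and regularity at $\Gamma$ in Section 6. Section 7 bounds the velocities and completes the proof of the main theorem. Section 8 proves optimality.

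\section{Notation and statement of the main results}

\subsection{Coordinates near the singular set}
Near $\pa\Omega$ write $x=x_\parallel(y)-z\,n(y)$, where $y=(y_1,y_2)$ are local coordinates on $\pa\Omega$ and $z\geq0$. The Euclidean metric is $dz^2+g_{ij}(y,z)\,dy_i\,dy_j$. Put $u=-v\cdot n$, $\eta_i=v\cdot\pa_{y_i}x$ and $Y=(t,y,\eta)$. Reflection is the map $u\mapsto-u$, and $\Gamma=\{z=u=0\}$. The characteristics of a field $E$ satisfy
\begin{equation}\label{char}
\dot y_i=g^{ij}\eta_j,\quad \dot\eta_i=E\cdot\pa_{y_i}x-\tfrac12\pa_{y_i}g^{jl}\eta_j\eta_l,\quad \dot z=u,\quad \dot u=-E\cdot n-\tfrac12\pa_zg^{jl}\eta_j\eta_l .
\end{equation}
We abbreviate this as $\dot Y=b(Y,z)$, $\dot z=u$, $\dot u=-a(Y,z)$. Let $a_0,b_0$ be the values at $z=0$, and let $\tilde a=a-a_0$. If $E\cdot n=h$ on $\pa\Omega$, then $a_0$ does not depend on $E$, and $a_0\geq\min h>0$ by convexity. Define
\begin{equation}\label{rtheta}
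r=(u^2+2a_0z)^{1/2},\qquad\theta=-\frac ur\in[-1,1],\qquad\text{so that}\quad z=\frac{r^2(1-\theta^2)}{2a_0}.
\end{equation}
A reflection takes $\theta=1$ to $\theta=-1$, so we regard $\theta$ as a point of $\R/2\mathbb Z$. In formulas it stands for its representative in $[-1,1]$. With $\kappa=b\cdot\nabla_Ya_0/(2a_0)$, differentiation gives
\begin{equation}\label{polar}
\frac{\dot r}{r}=\gamma:=(1-\theta^2)\kappa+\frac{\theta\tilde a}{r},\qquad
r\dot\theta=\omega:=a_0+(1-\theta^2)(\tilde a-r\theta\kappa).
\end{equation}

\subsection{Function spaces}
For an integer $j\geq0$ and $j<q\leq j+1$, put $\Lambda^q=C^{j,q-j}$, and put $\Lambda^0=L^\infty$. Thus $\Lambda^1$ is the Lipschitz class. Times and velocities range over bounded sets. Constants may depend on these sets, except in Proposition \ref{Qbound}.

A function of $(t,x)$ belongs to the \emph{conormal class} $\Cc^q$ if it is locally $\Lambda^q$ in the interior and, near $\pa\Omega$, has finite $\Lambda^q$ norm as a function of $(t,y,\log z)$. We use the same notation for functions of $(Y,z)$, for functions of $(Y,z,u)$ away from $\Gamma$, and for functions of $(Y,r)$, with $\log r$ in place of $\log z$.

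Near $\Gamma$, the statement $U\in r^\nu\Cc^q$ means that $r^{-\nu}U(Y,r,\theta)$ is bounded in $\Cc^q$ for each fixed $\theta$, uniformly in $\theta$. By \eqref{rtheta}, a $\Cc^q$ function of $(Y,z)$ is also in $\Cc^q$ in this sense.

We use the usual rules for products and compositions, and the following standard facts (see \cite{Tr} for H\"older spaces).
\begin{itemize}
\item[(F1)] Let the right side of an ODE be bounded in $\Lambda^q$, $q\geq1$, in the unknowns and parameters, uniformly in the independent variable. Then on bounded intervals the solution is bounded in $\Lambda^q$ as a function of data and parameters. This remains true for $q<1$ if the right side is also Lipschitz in the unknowns.
\item[(F2)] The $\Lambda^q$ norms are, up to constants, logarithmically convex in $q\geq0$.
\item[(F3)] Let $q\notin\mathbb N$. A bounded function on a box is in $\Lambda^q$ if and only if its differences of a fixed order greater than $q$, with step $\delta$ in each coordinate direction, are $O(\delta^q)$.
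\item[(F4)] One has $z^q\Cc^q\subset\Lambda^q$. Consequently an even $\Lambda^q$ function of $\eps$ is a $\Lambda^{q/2}$ function of $\eps^2$, as one sees by subtracting its Taylor polynomial at $0$.
\end{itemize}

\subsection{Compatibility conditions}
Let $J=\int vf\,dv$, and let $\mathbb P$ be the orthogonal projection of $L^2(\Omega)^3$ onto gradients. It is bounded in $L^l$ for $1<l<\infty$, and in the H\"older spaces of non-integer order used below. Solutions satisfy $\pa_tE=-\mathbb PJ$ (see Section 3). The time derivatives at $t=0$ can therefore be computed from the data. Let $f^{(0)}=f_0$, let $E^{(0)}$ be its field, and put
\begin{equation}\label{jets}
f^{(j+1)}=-v\cdot\nabla_xf^{(j)}-\sum_{i=0}^j\binom ji E^{(i)}\cdot\nabla_vf^{(j-i)},\qquad E^{(j+1)}=-\mathbb P\int vf^{(j)}\,dv .
\end{equation}
We call $f_0$ \emph{compatible to order $m$} if
\[
f^{(j)}(x,v)=f^{(j)}(x,v^*)\qquad\text{for }x\in\pa\Omega,\quad 0\leq j\leq m .
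\]
For $m=1$ these are the compatibility conditions of \cite{HV}.

\subsection{The main results}
By a \emph{solution} we mean a bounded function $f$, compactly supported on compact time intervals, whose field is continuous and which is obtained by transporting $f_0$ along the reflected characteristics of that field. These characteristics are well defined by Lemma \ref{vel} and \eqref{loglip} below. Every compactly supported Lipschitz solution of \eqref{V}--\eqref{B} is of this kind.

\begin{theorem}\label{main}
Let $m\geq1$ be an integer and $m<s\leq m+1$. Let $\Omega$ be bounded and convex, with $\pa\Omega\in\Lambda^{s+3}$ and $h\in\Lambda^{s+1}$. Let $f_0\in\Lambda^s(\bar\Omega\times\R^3)$ have compact support, satisfy \eqref{data}, and be compatible to order $m$. Then \eqref{V}--\eqref{B} has a unique global solution, and for every $T>0$
\[
f\in\Lambda^\sigma([0,T]\times\bar\Omega\times\R^3),\qquad \sigma=\min\Big\{\frac s2,\frac{s+1}3\Big\},
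\]
and $E\in\Lambda^q([0,T]\times\bar\Omega)$ for all $q<\sigma+1$. Moreover $f$ is locally $\Lambda^s$ in $[0,T]\times\Omega\times\R^3$. If $f_0$ vanishes near $\Gamma$, then $f$ is $\Lambda^s$ up to the boundary.
\end{theorem}

For $s=1+\mu$, the last assertion recovers the theorem of \cite{HV}. The most useful cases without flatness are the following.

\begin{corollary}
Let $\pa\Omega$ and $h$ be smooth.
\begin{enumerate}
\item If $f_0\in C^{2,\mu}$ is compatible to order $2$, then $f\in C^{1,\mu/3}$ up to the boundary.
\item If $f_0\in C^{m,1}$ is compatible to order $m\geq1$, then $f\in\Lambda^{(m+2)/3}$ up to the boundary.
\item If $f_0\in C^\infty$, there is a solution in $C^\infty([0,\infty)\times\bar\Omega\times\R^3)$ if and only if $f_0$ is compatible to all orders.
\end{enumerate}
\end{corollary}

The necessity in (3) holds because a smooth solution has $\pa_t^jf(0)=f^{(j)}$. Statement (2) cannot be improved, even for smooth data.

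\begin{theorem}\label{sharp}
Let $\Omega$ be any smooth bounded convex domain, let $h>0$ be smooth, and let $m\geq1$. There is $f_0\in C_c^\infty(\bar\Omega\times\R^3)$, satisfying \eqref{data} and compatible to order $m$, such that for every $t>0$
\[
f(t)\notin\Lambda^q(\bar\Omega\times\R^3)\qquad\text{for all }q>(m+2)/3 .
\]
If $(m+2)/3$ is an integer, then also $f(t)\notin C^{(m+2)/3}(\bar\Omega\times\R^3)$.
\end{theorem}

\begin{remark}
The exponent in Theorem \ref{main} is thus optimal for every integer $s$, and $s>2$ is exactly the range in which all compatible $\Lambda^s$ data give $C^1$ solutions. For non-integer $s$ we do not claim that $\sigma$ is optimal.
\end{remark}

From now on we fix $p$ with $\max\{m,s-\frac12\}<p<s$. Under the hypotheses of Theorem \ref{main}, the coordinates $(y,z)$ are $\Lambda^{s+2}$ and the coordinates $(y,z,\eta,u)$ are $\Lambda^{s+1}$. The geometric coefficients in \eqref{char} and all their $z$-derivatives are $\Lambda^s$. Their values at $z=0$, and $a_0$, are $\Lambda^{s+1}$.

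\section{Construction of local solutions}

Call a field \emph{admissible} if it is continuous, is log-Lipschitz in $x$ uniformly in $t$, and satisfies $E\cdot n=h$ on $\pa\Omega$. It need not be a gradient.

\begin{lemma}[Velocity lemma]\label{vel}
For an admissible field, the reflected characteristics starting outside $\Gamma$ are unique, never reach $\Gamma$, depend continuously on the field, and preserve $dx\,dv$. Near $\Gamma$, the value of $r$ changes by a bounded factor along each of them, $\omega=a_0+O(r)$, and the time between two reflections is $2r/a_0+O(r^2)$.
\end{lemma}

\begin{proof}
We have $|\tilde a|\leq C\sqrt z\leq Cr$. Hence $\gamma$ is bounded, and the assertions near $\Gamma$ follow from \eqref{polar}. In particular each characteristic has finitely many reflections in bounded time, all transversal. Osgood's criterion gives uniqueness and continuous dependence. Preservation of measure is classical for regular fields and follows in general by approximation.
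\end{proof}

The Neumann Green function satisfies
\[
|\nabla_x\mathsf G|\leq C|x-x'|^{-2},\qquad|\nabla^2_x\mathsf G|+|\nabla_x\nabla_{x'}\mathsf G|\leq C|x-x'|^{-3}.
\]
See \cite[Proposition 1]{HV}; the mixed bound follows from local elliptic estimates in $x'$. Suppose $f_0$ is transported by an admissible field along trajectories $X(t)$ of speed at most $Q$. The field generated by $f(t)$ is $\iint\nabla_x\mathsf G(x,X(t))f_0$ plus a fixed $C^1$ field. Let $\delta=|t-t'|+|x-x'|\leq\frac12$, and split the integral at $|x-X(t)|=2(Q+1)\delta$. This gives, for the generated field,
\begin{equation}\label{loglip}
|E|\leq M,\qquad|E(t,x)-E(t',x')|\leq M\delta|\log\delta|,\qquad M=M(Q,\|f_0\|_\infty).
\end{equation}
For $t=t'$ this uses only a bound on $\rho$.

\begin{proposition}\label{local}
For bounded, compactly supported $f_0$ satisfying \eqref{data}, there is a solution on an interval whose length depends only on $\Omega$, $h$, $\|f_0\|_\infty$ and the maximal initial speed $Q_0$. Every solution satisfies \eqref{loglip} and $\pa_tE=-\mathbb PJ$, and conserves $\iint|v|^2f+\int|E|^2$.
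\end{proposition}

\begin{proof}
Take $M=M(Q_0+1,\|f_0\|_\infty)$ and $T=1/M$. The admissible fields on $[0,T]$ that satisfy \eqref{loglip} form a compact convex set in the uniform norm. Transporting $f_0$ and then solving the Neumann problem maps this set into itself, continuously by Lemma \ref{vel}. Schauder's theorem gives a solution.

For any solution and any $\psi\in C^1(\bar\Omega)$ we have $\frac d{dt}\int E\cdot\nabla\psi=-\frac d{dt}\int\rho\psi=-\int J\cdot\nabla\psi$. Hence $\pa_tE=-\mathbb PJ$. Since $\frac d{dt}\iint|v|^2f=2\int E\cdot J$, the energy is conserved.
\end{proof}

\section{The linear problem}

\subsection{Stability of the characteristics}
Consider two characteristics with small and comparable values $r_1,r_2$ of $r$. Write $\delta A=A_1-A_2$ and $r=r_1$, and put
\[
d=|\delta Y|+|\delta r|+r^2|\delta\theta|,
\]
where $|\delta\theta|$ is the distance in $\R/2\mathbb Z$.

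\begin{lemma}\label{stab}
Let $E$ be admissible, and suppose that $|E(t,x)-E(t',x')|\leq L(|t-t'|+|x-x'|+\eps)$ with $L\geq1$ and $0<\eps<1$. Then
\[
d(t)\leq Ce^{CL|t-t'|}(d(t')+\eps),
\]
where $C$ is independent of $L$, $\eps$ and $r$.
\end{lemma}

\begin{proof}
Put $\mathcal E=L(d+\eps)$. By \eqref{rtheta}, $|\delta z|\leq Cd$, so $\delta b$, $\delta\kappa$ and $\delta\tilde a$ are $O(\mathcal E)$. Also $|\tilde a|\leq CL(z+\eps)$, so $|\tilde a||\delta\theta|=O(\mathcal E)$. It follows that $\delta(\theta\tilde a)=O(\mathcal E)$. This includes the case where the shortest arc from $\theta_1$ to $\theta_2$ contains $\pm1$, for then $z_1,z_2\leq Cd$. Now \eqref{polar} gives
\[
\delta\dot Y=O(\mathcal E),\qquad r^2\delta\dot\theta=O(\mathcal E),\qquad\delta\dot r=r\kappa\,\delta(1-\theta^2)+O(\mathcal E).
\]
Here and below, coefficients are evaluated on the first characteristic.

We remove the remaining term with a corrector. The function $\chi(\theta)=\theta(1-\theta^2)/3$ is $C^{1,1}$ on $\R/2\mathbb Z$, and $\chi'=(1-\theta^2)-\frac23$. Since $\omega=a_0+O(r)$,
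\[
r^2\frac d{dt}\delta\chi=r\omega\,\delta\chi'+\chi'(\theta_2)\,r^2\delta\dot\theta=ra_0\,\delta(1-\theta^2)+O(\mathcal E).
\]
Let $\beta(t)$ be the mollification of $\kappa/a_0$ in time at scale $\eps$. It is bounded, $|\beta-\kappa/a_0|\leq CL\eps$ and $|\dot\beta|\leq CL$. Hence $D=\delta r-\beta r^2\delta\chi$ satisfies $\dot D=O(\mathcal E)$. Since $|\delta Y|+|D|+r^2|\delta\theta|$ is comparable to $d$, Gronwall's lemma applies.
\end{proof}

\subsection{Propagation of conormal regularity}
We say that an admissible field satisfies $(H_q)$ if
\[
E\in\Cc^{q+1}\qquad\text{and}\qquad\pa_zE\in\Cc^q.
\]
Then $E-E|_{z=0}\in\Cc^{q+1}\cap z\Cc^q\subset z^{1/2}\Cc^{q+1/2}$ by (F2). This half derivative will drive the bootstrap. For a function $U$ that satisfies the reflection condition, let $U_\pa(Y,r)$ be its value at $z=0$, $u=\pm r$. For small $r$ define the wedge
\[
\mathcal W_{t_0}=\{(Y,r):|t-t_0|\leq3r/(2a_0)\}.
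\]

\begin{lemma}\label{prop}
Assume $(H_q)$ with $\frac12<q\leq p$, and let $q_1=\min\{s,q+\frac12\}$.

\textup{(a)} Let $U$ be constant along characteristics. Suppose that each characteristic outside $\Gamma$ contains an interior point near which $U\in\Lambda^{q_1}$, or a boundary point near which $U_\pa\in\Lambda^{q_1}$. Then $U\in\Cc^{q_1}$ away from $\Gamma$. If also $E\in\Lambda^{q'}$ with $1\leq q'\leq q_1$, then $U\in\Lambda^{q'}$ away from $\Gamma$.

\textup{(b)} Let $U$ satisfy the reflection condition and $\dot U=S$ along characteristics near $\Gamma$, where $S\in r^\nu\Cc^{q'}$ and $0<q'\leq q_1$. If $U_\pa\in r^\nu\Cc^{q'}$ on some $\mathcal W_{t_0}$, then $U\in r^\nu\Cc^{q'}$ near $\Gamma$.
\end{lemma}

\begin{proof}
(a) The flow is $\Lambda^{q_1}$ in the interior. Near a transversal reflection, parametrize the arc from $(Y,z,u)$ to the wall by its height $\lambda z$, $0\leq\lambda\leq1$. Then
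\[
\frac d{d\lambda}(Y,u)=\frac zu\,(b,-a)(Y,\lambda z).
\]
By (F1), the map to the wall is $\Cc^{q_1}$, and it is $\Lambda^{q'}$ if $E$ is. For fixed $z$ it is a local $\Lambda^{q_1}$ diffeomorphism. So the regularity in the hypothesis passes along the whole characteristic, and composing $U_\pa$ with this map gives both conclusions.

(b) Lift $\theta$ to $\R$, so that reflections occur at the odd integers. Then $w=(Y,\log r)$ solves
\begin{equation}\label{phase}
\frac{dw}{d\theta}=\frac r\omega\,(b,\gamma).
\end{equation}
The right side is in $r\Cc^{q_1}$, because $\tilde a/r=z^{-1/2}\tilde a\,((1-\theta^2)/2a_0)^{1/2}$. Fix $\theta\in[-1,1]$. For odd $j$ with $|j|\leq C/r$, let $\Phi_j(w)$ be the value at $j$ of the solution that equals $w$ at $\theta$. Then
\[
U(w,\theta)=U_\pa(\Phi_j(w))-I_j(w),\qquad I_j=\int_\theta^j\frac{rS}{\omega}\,d\theta'.
\]
After rescaling the independent variable, (F1) shows that $\Phi_j$ is bounded in $\Lambda^{q_1}$ on unit balls, and $r^{-\nu}I_j$ in $\Lambda^{q'}$. Their values and their derivatives of order less than $q'$ change by $O(r)$ when $j$ changes by $2$.

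Every characteristic has a reflection with $|t-t_0|\leq r/a_0+O(r^2)$. Hence two points at distance $\delta\leq cr$ are mapped into $\mathcal W_{t_0}$ by the same $\Phi_j$. Two points at distance $\delta\geq cr$ are mapped into it by $\Phi_j$ and $\Phi_{j'}$ with $|j-j'|\leq C\delta/r$, and this change of index costs only $O(\delta)$. In both cases the chain rule gives the required H\"older estimate.
\end{proof}

\subsection{Gliding coordinates}\label{glide}
Assume $(H_p)$. Then $b_0\in\Lambda^{p+1}$. Let $\xi$ be the value at time $0$ of $(y,\eta)$ along the solution of $\dot Y=b_0(Y)$. The map $Y\mapsto(t,\xi)$ is a $\Lambda^{p+1}$ diffeomorphism, and along characteristics
\begin{equation}\label{straight}
\dot\xi=zb_1,\qquad\tilde a=za_1,\qquad\text{with}\quad a_1,\ b_1,\ \kappa\in\Cc^p .
\end{equation}
If also $E\in\Lambda^{q+1}$ with $q\leq p$, then $a_1,b_1,\kappa\in\Lambda^q$. Since $\xi$ changes by only $O(r^2)$ along a characteristic, we may work in a single chart for $\xi$. We write $\varphi(\xi)$ for the restriction of $f_0$ to $\Gamma$.

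\section{Conormal regularity of the solution}

In this section and the next, $f$ is a solution on $[0,T_*)$ with data as in Theorem \ref{main}. All estimates are for compact time intervals.

\subsection{Estimates for the density and the field}

\begin{lemma}\label{mom}
Let $0<q\leq s$ and $0\leq\nu<1$. If $f\in\Cc^q$ away from $\Gamma$ and $f\in r^{-\nu}\Cc^q$ near $\Gamma$, then $\rho,J\in\Cc^q$.
\end{lemma}

\begin{proof}
We have $dv=(\det g)^{-1/2}d\eta\,du$. After a cutoff in $r$, only the region $r\leq r_0$ needs attention. At fixed $(Y,z)$, replace $u$ by $\theta$. Then $r=(2a_0z/(1-\theta^2))^{1/2}$ and $|du|=r\,d\theta/(1-\theta^2)$. For fixed $\theta$, the new integrand has $\Lambda^q$ norm at most $Cr^{1-\nu}/(1-\theta^2)$ on a unit ball in $(Y,\log z)$. Its integral therefore has norm at most $C\int_{r\leq Cr_0}r^{-\nu}du$, which is bounded because $r\geq|u|$.
\end{proof}

\begin{lemma}\label{ell}
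Let $0<q<q'\leq s$. If $\rho,J\in\Cc^{q'}$, then $E$ satisfies $(H_q)$. If $\rho,J\in\Lambda^{q'}$, then $E\in\Lambda^{q+1}$.
\end{lemma}

\begin{proof}
We may assume that $q,q'\notin\mathbb N$. We use the parameter trick (cf.\ \cite{An}). Let $X$ be one of $\pa_{y_i}$, $z\pa_z$ or, in the interior, $\pa_{x_i}$, multiplied by a cutoff. Its flow $\Psi_\lambda$ preserves $\bar\Omega$ and is $\Lambda^{s+2}$ in $(\lambda,x)$.

The function $\phi\circ\Psi_\lambda$ solves the Neumann problem for the pulled-back metric. The metric and the boundary datum are $\Lambda^s$ in $\lambda$ with values in $C^1$. The source $\rho\circ\Psi_\lambda$ is $\Lambda^{q'}$ in $\lambda$ with values in $L^\infty$. For $3<l<\infty$, the map $(\phi,c)\mapsto(\Delta\phi+c,\pa_n\phi)$ is an isomorphism from $(W^{2,l}/\R)\times\R$ onto $L^l\times W^{1-1/l,l}(\pa\Omega)$. Hence $E_\lambda=E\circ\Psi_\lambda$ is $\Lambda^{q'}$ in $\lambda$ with values in $W^{1,l}$. Since $\pa_\lambda E_\lambda=X\cdot\nabla E_\lambda$, it is also $\Lambda^{q'+1}$ with values in $L^l$. Both statements hold for $E_\lambda=E(t+\lambda)$ as well, because $\pa_tE=-\mathbb PJ$.

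Apply the inequality $\|\cdot\|_\infty\leq C\|\cdot\|_{L^l}^{1-3/l}\|\cdot\|_{W^{1,l}}^{3/l}$ to differences of high order in $\lambda$ with step $\delta$. They are $O(\delta^{q'+1-3/l})$. For large $l$, (F3) gives $E\in\Cc^{q+1}$. The equations $\nabla\cdot E=\rho$ and $\nabla\times E=0$ express $\pa_zE$ through $\nabla_yE$ and $\rho$, so $\pa_zE\in\Cc^q$.

For the second assertion, use the Schauder estimates in $x$, the preceding argument in $t$, and (F3).
\end{proof}

\subsection{The initial layer}
By \eqref{jets}, $f^{(j)}\in\Lambda^{s-j}$ for $j\leq m$, and $E^{(j)}\in\Lambda^{p+1-j}$ for $j\leq m+1$. Compatibility gives $E^{(j)}\cdot n=0$ for $1\leq j\leq m+1$. The trace theorem in H\"older spaces provides a field $\bar E\in\Lambda^{p+1}(\R\times\R^3)$ with
\[
\pa_t^j\bar E(0)=E^{(j)}\quad\text{in }\Omega,\qquad j\leq m+1 .
\]
On $\pa\Omega$, the function $\bar E\cdot n-h$ and its first $m+1$ time derivatives vanish at $t=0$. We can therefore correct the normal component so that $\bar E$ is admissible. Let $\bar f$ be the transport of $f_0$ by $\bar E$, with reflections, for $t\in\R$.

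\begin{lemma}\label{layer}
We have $\bar f\in\Cc^s$, both near and away from $\Gamma$. In the gliding coordinates of $\bar E$, we have $\bar f-\varphi\in r^2\Cc^{s-1}$ near $\Gamma$.
\end{lemma}

\begin{proof}
Extend $f_0$ to a $\Lambda^s$ function on $\R^6$, and let $F\in\Lambda^s$ be its transport by $\bar E$ without reflections. Then $\pa_t^jF(0)=f^{(j)}$ for $j\leq m$, and $\bar f=F$ near interior points of $\{t=0\}$. Near boundary points of $\{t=0\}$ outside $\Gamma$, and on all of $\mathcal W_0$,
\begin{equation}\label{two}
\bar f_\pa(Y,r)=F(Y,0,-r)\quad(t\geq0),\qquad\bar f_\pa(Y,r)=F(Y,0,r)\quad(t\leq0).
\end{equation}
By compatibility, the two pieces agree to order $m$ at $t=0$. So $\bar f_\pa\in\Lambda^s$ on these sets, and Lemma \ref{prop} gives $\bar f\in\Cc^s$.

The derivative of $\bar f-\varphi$ along characteristics is $-zb_1\cdot\nabla\varphi\in r^2\Cc^{s-1}$. By Lemma \ref{prop}(b), it remains to prove the second assertion on $\mathcal W_0$. Replace $t$ by $\tau=\int_0^ta_0(t',\xi)\,dt'$. On $z=0$ the equation for $F$ reads
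\begin{equation}\label{wave}
(\pa_\tau-\pa_u)F=-uZ,\qquad Z=a_0^{-1}\pa_zF\in\Lambda^{s-1}.
\end{equation}
Let $\mu=s-m$, and let $D$ be a derivative in $(\tau,\xi)$ of order at most $m-1$. On $z=0$ put $H=D(F-\varphi)$ and $\zeta=DZ\in\Lambda^\mu$, so that $(\pa_\tau-\pa_u)H=-u\zeta$.

At $\tau=0$, both $H$ and $\pa_\tau H$ are even in $u$. The odd part of the equation gives $\pa_uH=u\zeta_e$ there, where $\zeta_e$ is the even part of $\zeta$. In particular $\pa_\tau H=0$ at $\tau=u=0$. Applying this to lower-order derivatives, and using the definition of $\varphi$, we get $H=0$ at $\tau=u=0$. Integration along the lines $\tau+u=\mathrm{const}$ now yields, with $\xi$ suppressed,
\[
H(\tau,u)=(u+\tau)^2\int_0^1\lambda\,\zeta_e(0,\lambda(u+\tau))\,d\lambda-\tau\int_0^1(u+\lambda\tau)\,\zeta((1-\lambda)\tau,u+\lambda\tau)\,d\lambda .
\]
The value $\zeta_0(\xi)=\zeta(0,0)$ contributes exactly $u^2\zeta_0/2$. On $|\tau|+|u|\leq Cr$, the rest is a sum of quadratic monomials in $(\tau,u)$ times functions that are $O(r^\mu)$ and bounded in $\Lambda^\mu$. Its $\Lambda^\mu$ norm is therefore $O(r^2)$. So $H|_{u=\pm r}\in r^2\Cc^\mu$ on $\mathcal W_0$.

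The other conormal derivatives of $F-\varphi$ of order at most $m-1$ are combinations of terms $u^j\pa_u^jDF$ with $j\geq1$ and $j+\operatorname{ord}D\leq m-1$. For $j\geq2$ these are plainly in $r^2\Cc^\mu$. For $j=1$, \eqref{wave} gives $u\pa_uDF=u\pa_\tau DF+u^2DZ$, and the case just treated applies. Since the two pieces in \eqref{two} match, the proof is complete.
\end{proof}

\subsection{The bootstrap}
We extend the solution to $t<0$ by setting $E=\bar E$ and $f=\bar f$ there.

Suppose that for $t\geq0$ we have $\rho,J\in\Cc^{q'}$ and $f\in\Lambda^{q'}$ locally in the interior, where $q'\leq s$. Differentiating \eqref{V} and $\pa_tE=-\mathbb PJ$ shows inductively that $\pa_t^jf(0+)=f^{(j)}$ and $\pa_t^{j+1}E(0+)=E^{(j+1)}$ for $j<q'$. Hence, for $q\leq p$, the conclusions of Lemma \ref{ell} hold for the extended field across $t=0$. We use this below without comment.

\begin{proposition}\label{conormal}
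The field satisfies $(H_p)$. Moreover $f\in\Cc^s$ near and away from $\Gamma$, and $f-\varphi\in r^2\Cc^{s-1}$ near $\Gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1: $E$ is Lipschitz.} Away from $\Gamma$, use the charts $(x,v)$ and $(y,\eta,r,\theta)$, with $\theta\in\R/2\mathbb Z$. Since $\tilde a=0$ at $\theta=\pm1$, the characteristic vector field has the same modulus of continuity as $E$ in these charts. Also $f_0$ is Lipschitz in them. So $f$ is H\"older continuous away from $\Gamma$ by \eqref{loglip}, and it is Lipschitz there if $E$ is.

Near $\Gamma$, take two points with the same $\theta$ at distance $\delta\leq1$ in $(Y,\log r)$. Move one along its characteristic to the time of the other. Then $d\leq C\delta$. At time $0$ we have, for bounded $d$,
\begin{equation}\label{dataLip}
|\delta f_0|\leq C(|\delta Y|+|\delta r|+r|\delta\theta|)\leq C\min\{d^{1/2},d/r\}.
\end{equation}
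When $d(t')$ is small, \eqref{loglip} allows us to apply Lemma \ref{stab} with $\eps=d(t')$ and $L=C|\log\eps|$. This gives $d(t)\leq Cd(t')^{1/2}$ for $|t-t'|\leq c$. Iterating, we find $f\in\Cc^\lambda$ for some $\lambda>0$. Lemmas \ref{mom} and \ref{ell} show that $E$ is Lipschitz.

\emph{Step 2: $(H_{2/3})$ holds.} Now Lemma \ref{stab} applies with $L$ fixed and $\eps\to0$. By \eqref{dataLip}, $|\delta f|\leq C\min\{1,\delta/r\}$, so $f\in r^{-3/4}\Cc^{3/4}$ near $\Gamma$. Apply Lemmas \ref{mom} and \ref{ell}.

\emph{Step 3: iteration.} Assume $(H_q)$ with $\frac12<q\leq p$. Every characteristic passes through $\{t<0\}$, where $f=\bar f$. Lemmas \ref{layer} and \ref{prop}, with $t_0=-1$, give $f\in\Cc^{q_1}$ for $q_1=\min\{s,q+\frac12\}$. Lemmas \ref{mom} and \ref{ell} then give $(H_{q'})$ for every $q'<q_1$ with $q'\leq p$. After finitely many steps $q=p$ and $q_1=s$. Finally apply Lemma \ref{prop}(b) to $f-\varphi$, with $S=-zb_1\cdot\nabla\varphi$.
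\end{proof}

\section{Regularity at the singular set}

Let $k(t,\xi,\alpha)$, with $\alpha=r^2$, be the restriction of $f$ to the section $\theta=0$ near $\Gamma$. On this section $u=0$ and $\alpha=2a_0z$. Membership in $\Lambda^q$ will refer to the variables $(t,\xi,\alpha)$, up to $\alpha=0$. By Proposition \ref{conormal},
\begin{equation}\label{kreg}
k-\varphi\in r^2\Cc^{s-1}\cap\Cc^s .
\end{equation}
In gliding coordinates, \eqref{phase} becomes
\begin{equation}\label{sys}
\begin{gathered}
\frac d{d\theta}(t,\xi,\log r)=\frac r\omega\,(1,zb_1,\gamma),\\
\gamma=(1-\theta^2)\Big(\kappa+\frac{r\theta a_1}{2a_0}\Big),\qquad\omega=a_0+(1-\theta^2)(za_1-r\theta\kappa).
\end{gathered}
\end{equation}
Let $\Tt$ be the map from $\theta=0$ to $\theta=2$, written in the variables $(t,\xi,\log r)$. Then $k\circ\Tt=k$.

\subsection{Averaging over the bounces}
Let $N=m+2$. Let $c_j=-c_{-j}$, $|j|\leq N$, be the numbers such that $\sum c_jP(j)=P'(0)$ for all polynomials $P$ of degree at most $2N$. Following \cite{GV}, we associate with a map $\Tt$ near the identity the vector field
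\[
W=\sum_{|j|\leq N}c_j\Tt^j,
\]
and denote its flow by $e^{\tau W}$. Since $\sum c_j=0$, this construction commutes with affine changes of variables.

\begin{lemma}\label{interp}
Let $\Tt=\mathrm{Id}+\eps V$, with $V$ bounded in $\Lambda^p$ and $\eps$ small. Then $W/\eps$ is bounded in $\Lambda^p$, $W=\eps V+O(\eps^2)$, and $e^W=\Tt+O(\eps^{p+1})$.

Suppose also that $K\circ\Tt=K$, with $K$ bounded in $\Lambda^q$, $1\leq q\leq p$. Then $K\circ e^{\tau W}-K=O(\eps^q)$ for $|\tau|\leq C/\eps$. For integer $\tau$ the error is $O(\eps^p)$.
\end{lemma}

\begin{proof}
The first two assertions follow from $\sum c_j=0$ and $\sum jc_j=1$.

Let $w_j=\Tt^jw$. The $i$-th forward difference of this sequence is $\eps^iV_i(w_j)$, where $V_1=V$ and $V_{i+1}=(V_i\circ\Tt-V_i)/\eps$. For $i\leq m+1$, $V_i$ is bounded in $\Lambda^{p+1-i}$. Hence the difference of order $m+2$ is $O(\eps^{p+1})$. Let $P$ be the polynomial of degree at most $m+1$ with $P(j)=w_j$ for $0\leq j\leq m+1$. By Newton's formula, $P^{(i)}=O(\eps^i)$ on bounded intervals for $i\geq1$, and $w_j=P(j)+O(\eps^{p+1})$ for $|j|\leq2N$. Therefore
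\[
W(P(j))=P'(j)+O(\eps^{p+1}),\qquad|j|\leq N.
\]
By Taylor's formula, $W\circ P-P'$ is within $O(\eps^{p+1})$ of a polynomial of degree at most $m$ on $[-N,N]$. Being $O(\eps^{p+1})$ at the integers, it is so on the whole interval. Gronwall's lemma gives $e^{\tau W}w=P(\tau)+O(\eps^{p+1})$ for $|\tau|\leq1$, which proves the third assertion.

Since $K$ is Lipschitz, $K\circ e^W-K=O(\eps^{p+1})$. Summing gives the claim for integer $\tau$. Finally, $K\circ P$ is within $O(\eps^q)$ of a polynomial of degree at most $m$, and it equals $K(w)$ at $0,\dots,m+1$. So $K\circ P=K(w)+O(\eps^q)$ on $[-1,1]$, which handles the fractional part of $\tau$.
\end{proof}

Assume in the rest of this subsection and in the next that $s\geq2$, so that $\sigma=(s+1)/3\leq s-1$. Near an orbit through a point with $\xi=\xi_*$ and $r=r_*$, use the variables
\begin{equation}\label{rescale}
\big(t,\ r_*^{-2}(\xi-\xi_*),\ \log(r/r_*)\big).
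\end{equation}
They stay bounded along the orbit. By \eqref{straight}, \eqref{sys} and \eqref{kreg}, Lemma \ref{interp} applies with $\eps=r_*$, $K=r_*^{-2}(k-\varphi(\xi_*))$ and $q=s-1$.

The time component of $W$ is $W^t=2r/a_0+O(r^2)$. So the integral curves of $W$ solve
\begin{equation}\label{aver}
\frac{d\xi}{dt}=\alpha A,\qquad\frac{d\alpha}{dt}=\alpha B,\qquad\text{where}\quad A=\frac{W^\xi}{r^2W^t}\in\Cc^p,\quad B=\frac{2W^{\log r}}{W^t}\in\Cc^p .
\end{equation}
Let $\hat k$ be constant on these curves and equal to $k$ at $t=0$, and put $R=k-\hat k$. Note that $k|_{t=0}$ is a restriction of $f_0$, so it is in $\Lambda^s$ and equals $\varphi$ at $\alpha=0$.

\begin{lemma}\label{rem}
We have $\hat k-\varphi\in r^2\Cc^{s-1}$, and $R\in r^{s+1-q}\Cc^q$ for $0\leq q\leq s-1$. In particular $R\in\Lambda^\sigma$.
\end{lemma}

\begin{proof}
The flow of \eqref{aver} back to $t=0$ changes both $\xi$ and $\alpha$ by functions in $\alpha\Cc^p$. This gives the first claim, and with \eqref{kreg} it gives $R\in r^2\Cc^{s-1}$. Lemma \ref{interp} gives $R=O(r^{s+1})$. Now interpolate by (F2). For $q=\sigma$ we obtain $R\in\alpha^\sigma\Cc^\sigma$, and (F4) applies.
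\end{proof}

\subsection{Smoothness of the averaged flow}
The system \eqref{sys} contains odd powers of $r=\sqrt\alpha$. A reversal symmetry removes them from \eqref{aver}.

\begin{lemma}\label{even}
Let $E\in\Lambda^{q+1}$, where $q=0$ or $q$ is a non-integer in $(0,p/2]$. Then $A$, $B$ and $W^t/r$ are in $\Lambda^q$, and $\hat k\in\Lambda^{q'}$ for all $q'<q+\frac12$.
\end{lemma}

\begin{proof}
For $q=0$ the first assertion is already known, so let $q>0$. In \eqref{sys} substitute
\[
r=\eps e^\lambda,\qquad z=\alpha e^{2\lambda}(1-\theta^2)/(2a_0),\qquad\lambda|_{\theta=0}=0,
\]
and regard $\eps$, of either sign, and $\alpha$ as independent small parameters. The original system corresponds to $\eps=\sqrt\alpha$. The new system for $(t,\xi,\lambda)$ is invariant under $(\eps,\theta)\mapsto(-\eps,-\theta)$. Since $c_{-j}=-c_j$, the function
\[
\frac W\eps=\sum_jc_j\int_0^{2j}\frac{e^\lambda}\omega\,(1,zb_1,\gamma)\,d\theta
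\]
is even in $\eps$. Divide its $\xi$ component by the explicit factor $\alpha$ contained in $z$.

Since $a_1,b_1,\kappa\in\Cc^p$, the resulting function is $\Lambda^p$ in $\eps$, uniformly in the other variables. By (F4) it is $\Lambda^{p/2}$ in $\eps^2$. Since $a_1,b_1,\kappa\in\Lambda^q$, it is $\Lambda^q$ in $(t,\xi,\alpha)$, uniformly in $\eps$, by (F1). By (F3) it is jointly $\Lambda^q$ in $(t,\xi,\alpha,\eps^2)$. Setting $\eps^2=\alpha$ proves the first assertion.

Now let $q\geq0$, and let $\Delta_\delta$ be the forward difference in $\alpha$. Then
\[
\Delta_\delta^N(\alpha A)=\alpha\,\Delta^N_\delta A+N\delta\,\Delta_\delta^{N-1}A(\alpha+\delta).
\]
The last term is $O(\delta^{q+1})$. If $\alpha\leq\sqrt\delta$, the first term is $O(\delta^{q+1/2})$. If $\alpha\geq\sqrt\delta$, then $A\in\Cc^p$ bounds it by $C\alpha(\delta/\alpha)^p\leq C\delta^{(p+1)/2}\leq C\delta^{q+1/2}$. In the variables $(t,\xi)$, the function $\alpha A$ is $\Lambda^p$, and $p>q+\frac12$. Hence $\alpha A\in\Lambda^{q'}$ by (F3), and it is Lipschitz by (F4). The same holds for $\alpha B$. So the flow of \eqref{aver} is $\Lambda^{\max\{q',1\}}$, and $\hat k\in\Lambda^{q'}$.
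\end{proof}

\subsection{Regularity of $f$}

\begin{proposition}\label{reg}
The solution has all the regularity stated in Theorem \ref{main}, for every $T<T_*$. If $s\geq2$, then $\hat k\in\Lambda^{q'}$ for some $q'>\sigma$.
\end{proposition}

\begin{proof}
Near $\Gamma$ we have $f=k\circ\Pi$, where $\Pi$ follows a characteristic, without reflection, to the point where $u=0$. The map $\Pi$ is obtained by solving $d(Y,z)/du=-(b,u)/a$, which is not singular. So $\Pi\in\Lambda^q$ if $E\in\Lambda^q$ and $1\leq q\leq s$. Together with Lemma \ref{prop}(a), this gives, for $0<q\leq s$,
\begin{equation}\label{ktof}
k\in\Lambda^q\ \text{ and }\ E\in\Lambda^{\max\{q,1\}}\quad\Longrightarrow\quad f\in\Lambda^q .
\end{equation}

If $s<2$, then \eqref{kreg} and (F2) give $k-\varphi\in r^s\Cc^{s/2}$. So $k\in\Lambda^{s/2}$ by (F4), and $f\in\Lambda^{s/2}$.

Let $s\geq2$, and suppose that $E\in\Lambda^{q+1}$ with $q$ as in Lemma \ref{even}. This holds for $q=0$. Lemmas \ref{rem} and \ref{even} and \eqref{ktof} give $f\in\Lambda^{\min\{\sigma,q'\}}$ for all $q'<q+\frac12$. Lemma \ref{ell} then gives $E\in\Lambda^{q''+1}$ for all $q''<\min\{\sigma,q+\frac12\}$. Since $\sigma-\frac12\leq(s-1)/2<p/2$, finitely many steps lead to an allowed value $q>\sigma-\frac12$. Then $\hat k\in\Lambda^{q'}$ for some $q'>\sigma$, and $f\in\Lambda^\sigma$.

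In both cases Lemma \ref{ell} gives the claim for $E$. Interior regularity is part of Proposition \ref{conormal}. If $f_0$ vanishes near $\Gamma$, so does $f$, by Lemma \ref{vel}. Alternating Lemmas \ref{prop}(a) and \ref{ell} then gives $f\in\Lambda^s$.
\end{proof}

\section{Global bound for the velocities}

For completeness we give a short version of Pfaffelmoser's argument with reflections (cf.\ \cite{Pf,Sc,HV}; a different proof is in \cite{W2}).

\begin{proposition}\label{Qbound}
Let $f$ be a solution on $[0,T]$, and let $Q$ be $1$ plus the largest speed in its support. Then $Q\leq C(1+T)^5$, where $C$ depends only on $\Omega$, $h$ and $f_0$.
\end{proposition}

\begin{proof}
Conservation of energy bounds $\iint|v|^2f$, and hence $\|\rho\|_{5/3}$. We use the standard estimate
\begin{equation}\label{pot}
\int\frac{\rho(x')}{|x-x'|^2}\,dx'\leq C\|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9},
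\end{equation}
which gives $|E|\leq CQ^{4/3}$. Put $P=Q^{3/5}$, $M=Q^{7/10}$ and $\Delta=cP/Q^2$, with $c$ small. Fix a trajectory $\hat X$ in the support and a time interval $I$ of length at most $\Delta$. We estimate $\int_I\iint f_0\,|X-\hat X|^{-2}$.

Each particle moves by at most $c$ during $I$. Those that stay a fixed distance from $\hat X$ contribute $C\Delta$. The others lie with $\hat X$ in a single chart. Put $\mathsf v=v$ in an interior chart and $\mathsf v=(\dot y,|\dot z|)$ in a boundary chart. Then $|\mathsf v|$ is comparable to $|v|$, $\mathsf v$ is continuous at reflections, and $|\dot{\mathsf v}|\leq CQ^2$. So $\mathsf v$ varies by at most $P/100$ on $I$. Let $S$ and $D$ be the values of $|\mathsf v|$ and $|\mathsf v-\hat{\mathsf v}|$ at the start of $I$.

Particles with $\min\{S,D\}\leq P$ have spatial density at most $CP^3$. By \eqref{pot} they contribute $C\Delta P^{4/3}$. For the others put $\eps=M/(S^2D)$. The times with $|X-\hat X|\leq\eps$ contribute at most
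\[
C\Delta M\int_{P/2\leq|\mathsf v|,\,|\mathsf v-\hat{\mathsf v}|\leq CQ}\frac{d\mathsf v}{|\mathsf v|^2|\mathsf v-\hat{\mathsf v}|}\leq C\Delta M\log(2Q).
\]

For the remaining times, note that one component of $\mathsf v-\hat{\mathsf v}$ has modulus at least $D/4$ throughout $I$. Unless it is the normal component, the corresponding coordinate difference is monotone with speed at least $D/4$. If it is the normal component, the particle with the larger $|\dot z|$ never has $\dot z=0$, so it is reflected at most once. Then $z-\hat z$ is monotone with speed at least $D/4$ on each of two subintervals. In both cases
\[
\int_I\frac{\mathbf 1_{|X-\hat X|\geq\eps}}{|X-\hat X|^2}\,dt\leq\frac C{\eps D}=\frac{CS^2}M .
\]
By the energy bound, this part contributes $C/M\leq C\Delta Q^{7/10}$.

Altogether $\int_I|E(t,\hat X)|\,dt\leq C\Delta Q^{4/5}$. Summing over intervals gives $Q\leq C(1+T)Q^{4/5}$.
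\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{local} and \ref{Qbound} give a global solution, and Proposition \ref{reg} gives its regularity.

For uniqueness, note that $f\in\Cc^s$, and that $\pa_\theta f=O(r)$ near $\Gamma$ by \eqref{phase}. Hence $|\nabla_vf|\leq C/r$ near $\Gamma$, and $\int|\nabla_vf|\,dv\leq C\log(2+1/z)$, where $z$ is the distance to $\pa\Omega$. Let $(f',E')$ be another solution. Along its characteristics, $\frac d{dt}(f-f')=(E'-E)\cdot\nabla_vf$. The integral $\int_\Omega\log(2+1/z(x))|x-x'|^{-2}dx$ is bounded uniformly in $x'$. Therefore
\[
\|f(t)-f'(t)\|_{L^1}\leq C\int_0^t\|\rho-\rho'\|_{L^1}\,dt'\leq C\int_0^t\|f-f'\|_{L^1}\,dt',
\]
and $f'=f$.
\end{proof}

\section{Optimality of the exponent}

Let $\Omega$ and $h$ be smooth. We take $s=m+1$ and $\sigma=(m+2)/3$. Theorem \ref{sharp} follows from the two propositions of this section.

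\subsection{A criterion for singularity}

\begin{proposition}\label{crit}
Let $f_0$ be smooth and compatible to order $m$. Suppose that $\pa_uf^{(m+1)}\neq0$ at a point $\xi_0$ of $\Gamma$. Then for each $t_1>0$, the function $f(t_1)$ is in no $\Lambda^q$ with $q>\sigma$, and it is not in $C^\sigma$ if $\sigma$ is an integer.
\end{proposition}

\begin{proof}
We may take $\bar E$ and $F$ smooth, with $\bar E$ polynomial in $t$ near $t=0$. Since $f_0$ is smooth, the proof of Lemma \ref{rem} gives $\hat k-\varphi\in r^2\Cc^p$. Recall that $p>m$. Suppose that $f(t_1)$ has the excluded regularity.

\emph{Step 1: $R$ almost vanishes at points spaced by $r^3$.} For $t$ near $t_1$, define $\mathcal N(w)$ by $e^{-\mathcal NW}w\in\{t=0\}$. Along the curves \eqref{aver},
\[
r\mathcal N=\int_0^t\frac{r(t)}{r(t')}\,\frac{r(t')}{W^t}\,dt' .
\]
This function is in $\Cc^p$. By Lemma \ref{even} it converges uniformly, as $r\to0$, to a positive function of $(t,\xi)$. By (F2), $r\pa_r(r\mathcal N)\to0$. Hence $-\pa_\alpha\mathcal N$ is comparable to $r^{-3}$. For fixed $(t,\xi)$, the values of $\alpha$ at which $\mathcal N$ is an integer therefore have spacing comparable to $r^3$. At these values, Lemma \ref{interp} gives $R=O(r^{p+2})=o(r^{m+2})$.

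\emph{Step 2: $R=o(r^{m+2})$ everywhere.} Extend $f(t_1)$ and $E$ across $\pa\Omega$, and let $F_1$ be the transport of $f(t_1)$ without reflections. By Proposition \ref{reg}, both $E$ and $\hat k$ are in $\Lambda^q$ for some $q>\sigma$. So $F_1|_{u=0}-\hat k$ has Taylor expansions in $\alpha$ of degree $\lfloor\sigma\rfloor$, with remainder uniformly $o(|\delta\alpha|^\sigma)$.

If $|t-t_1|\leq r/a_0-r^{3/2}$, the arc through the point $(t,\xi,\alpha)$ of the section reaches time $t_1$ without reflection. This remains true when $\alpha$ changes by $O(r^3)$. On such an interval of $\alpha$, we have $R=F_1-\hat k$, so $R$ is within $o(r^{3\sigma})=o(r^{m+2})$ of a polynomial of degree $\lfloor\sigma\rfloor$. By Step 1, this polynomial is itself $o(r^{m+2})$. Lemma \ref{rem} gives $|\pa_tR|\leq Cr^{m+1}$. Hence $R=o(r^{m+2})$ on the larger set $|t-t_1|\leq r/a_0+r^{3/2}$.

Every orbit of $\Tt$ meets this set. Now $k\circ\Tt=k$ and $\hat k\circ e^W=\hat k$, and $r_*^{-2}\hat k$ is Lipschitz in the variables \eqref{rescale}. So Lemma \ref{interp} gives $R\circ\Tt-R=O(r^{p+3})$. Summing over $O(1/r)$ steps, we obtain $R=o(r^{m+2})$ for $-1\leq t\leq t_1$.

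\emph{Step 3: contradiction at $t=0$.} Consider $\bar f_\pa(t,\xi_0,r)$ for $|t|\leq r/a_0$. Follow the characteristic of $\bar E$ back from $\theta=1$ to $\theta=-2$. It arrives on the section at a negative time, where $\bar f=k=\hat k+o(r^{m+2})$. This map is bounded in $\Cc^p$ and changes $\xi$ by a function in $r^3\Cc^p$. So its composition with $\hat k-\varphi(\xi_0)$ has $\Lambda^p$ norm $O(r^2)$ in $t$. Therefore $\bar f_\pa(t,\xi_0,r)$ is within $o(r^{m+2})$ of a polynomial in $t$ of degree at most $m$.

On the other hand, \eqref{two}, compatibility and the hypothesis give
\[
\bar f_\pa=F(Y,0,r)+r\,t_+^{m+1}\,\psi(Y,r),
\]
where $\psi$ is smooth and nonzero at $t=r=0$, $\xi=\xi_0$. The first term is within $O(r^{m+3})$ of a polynomial in $t$ of degree $m+2$. Put $t=r\tau$, divide by $r^{m+2}$, and let $r\to0$. We find that $\tau_+^{m+1}$ is a polynomial near $\tau=0$, which is false.
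\end{proof}

\subsection{Construction of the data}
We start from an equilibrium. Let $\Theta$ be smooth, bounded and nondecreasing, and positive exactly on $(0,\infty)$. Put $\varrho(\lambda)=\int\Theta(\lambda-|v|^2/2)\,dv$. The functional
\[
\int_\Omega\Big(\frac12|\nabla\phi|^2+\int_0^\phi\varrho\Big)dx-\int_{\pa\Omega}h\phi\,dS
\]
is convex. It is coercive on $H^1$, because $\int h>0$ and $\varrho(+\infty)=+\infty$. Since $\varrho\leq C\lambda_+^{3/2}$, a minimizer $\phi_*$ is smooth. It solves $\Delta\phi_*=\varrho(\phi_*)$ with $\pa_n\phi_*=h$, so $f_*=\Theta(\phi_*-|v|^2/2)$ is a stationary solution. The function $\phi_*$ is subharmonic and somewhere positive. Hence $f_*>0$ near a point $\xi_0=(x_0,0)$ of $\Gamma$. In particular, this equilibrium is not flat.

\begin{proposition}
There is a compactly supported $f_0$ that satisfies \eqref{data} and the hypotheses of Proposition \ref{crit}.
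\end{proposition}

\begin{proof}
Let $\Ll=v\cdot\nabla_x+\nabla\phi_*\cdot\nabla_v$. We construct a smooth $\psi$, supported in a small coordinate box around $\xi_0$, such that:
\begin{enumerate}
\item[(i)] $\psi_j:=\Ll^j\psi|_{z=0}$ is even in $u$ for $j\leq m$;
\item[(ii)] $\pa_u\Ll^{m+1}\psi\neq0$ at $\xi_0$;
\item[(iii)] all velocity moments of $\psi$ of order at most $m+1$ vanish.
\end{enumerate}
Then $f_0=f_*+\eps\psi$ works for small $\eps$. Indeed, (iii) and \eqref{jets} give $E^{(0)}=\nabla\phi_*$ and, for $1\leq j\leq m+1$, $E^{(j)}=0$ and $f^{(j)}=\eps(-\Ll)^j\psi$.

\emph{Step 1: the Taylor series at $\Gamma$.} Give $u$ weight $1$ and $z$ weight $2$. The only part of $\Ll$ that lowers the weight is $\Ll_0=u\pa_z-a_0\pa_u$. For a homogeneous polynomial $P$ of weight $l$, consider the coefficients of $u^{l-j}$ in $\Ll_0^jP$, where $0\leq j\leq l$ and $l-j$ is odd. These are $\lceil l/2\rceil$ functionals on a space of dimension $\lfloor l/2\rfloor+1$.

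Suppose that they all vanish. On a parabola $u^2+2a_0z=r^2$ we have $\Ll_0=-a_0\,d/du$. So $P$ is a polynomial in $u$ there, all of whose derivatives agree at $u=\pm r$, and it is therefore constant. The kernel thus has dimension $1$ for even $l$ and $0$ for odd $l$, which shows that the functionals are independent.

By induction on the weight and Borel's lemma, we can prescribe all the odd Taylor coefficients of the traces $\Ll^j\psi|_{z=0}$ at $u=0$, as compactly supported functions of $(y,\eta)$. We choose them so that (ii) holds and the odd parts of $\psi_0,\dots,\psi_m$ vanish to infinite order at $u=0$.

\emph{Step 2: condition \textup{(i)}.} Let $\chi(y,\eta,u)$ vanish to infinite order at $u=0$. Add to $\psi$ the function $z^ju^{-j}\chi/j!$, cut off in $z$. This adds $\chi$ to $\psi_j$, leaves $\psi_0,\dots,\psi_{j-1}$ unchanged, and does not affect Taylor series at $u=0$. Doing this for $j=0,\dots,m$ in turn, we remove the odd parts.

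\emph{Step 3: condition \textup{(iii)}.} In the same way, we can add to each $\psi_j$ any even function supported in the box and away from $u=0$. Monomials are linearly independent on open sets. So for any given $M$ we can arrange that the Hadamard finite parts satisfy
\begin{equation}\label{fp}
\mathrm{f.p.}\iint u^l\eta^\nu\psi_j\,du\,d\eta=0\qquad\text{for all }y,\quad j\leq m,\quad l\in\mathbb Z,\quad|l|,|\nu|\leq M .
\end{equation}
For odd $l$ this holds by symmetry.

Now $\pa_z=u^{-1}(\Ll-b\cdot\nabla_Y+a\pa_u)$, and $a,b$ are polynomials in $\eta$. By induction, for $i\leq m$ the trace of $\pa_z^i\psi$ is a finite sum of derivatives of $\psi_0,\dots,\psi_i$, with coefficients of the form $c(y)u^l\eta^\nu$. Finite parts allow integration by parts. For large $M$, \eqref{fp} therefore shows that the velocity moments of $\psi$ of order at most $m+1$ are $O(z^{m+1})$. Multiply these moments by a dual family of bump functions of $(\eta,u)$, supported away from $u=0$, and subtract the result from $\psi$. This gives (iii) and affects neither (i) nor (ii).
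\end{proof}

\end{document}
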